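\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\pt}{{/\!/}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Brownian loops in negative curvature]{Brownian loops in negative curvature:
Poincar\'e versus logarithmic Sobolev.}
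\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Brownian bridge measure over the hyperbolic space does not satisfy the
logarithmic Sobolev inequality, and we find the optimal substitute: the logarithm has to be
replaced by its square root. These two statements, as well as the spectral gap, hold on each
homotopy class of loops in any compact negatively curved manifold. They are obtained by computing
the best rate in a Lyapunov condition. The obstruction comes from holonomy and needs no sign of
the curvature: if the logarithmic Sobolev inequality holds on one homotopy class of loops in a
compact manifold, then the universal cover is the product of a Euclidean space and a compact
manifold.
\end{abstract}

\maketitle

\section{\bf Introduction, framework and main results.}\label{intro}

The law of the Brownian bridge in $\R^n$ is Gaussian, so it satisfies the logarithmic Sobolev
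inequality \cite{G75}. What remains of this fact on a Riemannian manifold is a question which goes
back to Gross \cite{G91}. The bridge measure is formally $e^{-E(\gamma)}d\gamma$, where $E$ is the
energy of the path. On a simply connected manifold of non-positive curvature $E$ is convex, so
this case looks like the most favorable one. We shall see that the inequality nevertheless fails
in negative curvature, and we shall determine by how much.
\medskip

We first fix the framework. Throughout, $N$ is a complete simply connected Riemannian manifold of
dimension $n$ \emph{whose isometry group acts cocompactly}. The main examples are universal covers
of compact manifolds and simply connected homogeneous spaces. The curvature tensor of $N$ and its
derivatives are bounded, and the injectivity radius is positive. We write $p_t$ for the heat kernel
of $\frac12\Delta$.

Fix $x,y\in N$ and let $\mu$ be the law of the Brownian bridge $(X_s)_{0\le s\le1}$ from $x$ to
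$y$. Other lifetimes reduce to this one by rescaling the metric. Let
$\pt_{s,s'}:T_{X_s}N\to T_{X_{s'}}N$ be the stochastic parallel transport of the Levi-Civita
connection, and $\pt_s=\pt_{0,s}$. Denote by $\cC$ the set of cylinder functions
$f=f(X_{s_1},\dots,X_{s_l})$, where $0<s_1<\dots<s_l<1$ and $f$ is bounded and Lipschitz on $N^l$.
For $h\in H^1_0([0,1],T_xN)$ put
$$D_hf=\sum_i\langle\nabla_if,\pt_{s_i}h_{s_i}\rangle,\qquad
|Df|=\sup_{\|h'\|_2\le1}D_hf,\qquad \cE(f)=\int|Df|^2\,d\mu .$$
The closure of $\cE$ is the Ornstein-Uhlenbeck Dirichlet form \cite{DR,A00}, whose generator we
call $L$. Finally we set
$$\rho=\sup_{0\le s\le1}d(X_s,y),\qquad \Lambda=1+\rho .$$
The letters $c,C$ stand for positive constants which may depend on $N,x,y$ and may change from line
to line.

\begin{definition}\label{defPhi}
Let $\Phi$ be non-negative and non-decreasing on $\R^+$. We say that $\mu$ satisfies a (defective)
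$\Phi$-Sobolev inequality if, for all $f\in\cC$ with $\int f^2d\mu=1$,
$$\int f^2\,\Phi(f^2)\,d\mu\le C\,(\cE(f)+1).$$
\end{definition}

Since $u\log(e+u)\le u\log u+e$, the logarithmic Sobolev inequality $\Ent_\mu(f^2)\le C\,\cE(f)$
implies this inequality with $\Phi(u)=\log(e+u)$. So does its defective version, in which
$C\int f^2d\mu$ is added to the right hand side.
\medskip

For paths with a free endpoint, the logarithmic Sobolev inequality holds as soon as the Ricci
curvature is bounded (see \cite{CHL} and the references there). For pinned paths on a compact
manifold it holds with an additional unbounded potential (see \cite{G91} for Lie groups and
\cite{GM} in general), and Eberle \cite{Eb} found simply connected examples without spectral gap.
His examples rely on a stable closed geodesic, which cannot exist on a simply connected manifold of
negative curvature. For such manifolds the reference result is the following.

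\begin{theorem}\label{thmknown}\textbf{Aida \cite{A00}, Chen-Li-Wu \cite{CLW}.}
If $N$ is the hyperbolic space, then for all $f\in\cC$
$$\Ent_\mu(f^2)\le C\int\Lambda^2\,|Df|^2\,d\mu\qquad\text{and}\qquad\Var_\mu(f)\le C\,\cE(f).$$
\end{theorem}

Aida \cite{A15} extended the spectral gap to a class of manifolds containing the hyperbolic spaces,
under hypotheses on the Hessian of $\log p_t$. As far as we know, it has remained open whether the
weight in the first inequality can be removed, even for the hyperbolic plane.
\medskip

We approach this question through the link between Lyapunov functions and functional inequalities
found by Bakry, Cattiaux and Guillin \cite{BCG}: a drift condition at infinity, together with an
inequality on one large set, gives a global inequality. For a symmetric diffusion, the drift
condition $LW\le(b-\psi(\rho))W$, $W\ge1$, is only used after an integration by parts (see
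\cite{BCG}, Section 3, and \cite{BBCG}). We take the resulting estimate as a definition.

\begin{definition}\label{defLyap}
Let $\psi$ be non-negative and non-decreasing on $\R^+$. We say that $\mu$ satisfies a Lyapunov
inequality with rate $\psi$ if, for all $f\in\cC$,
$$\int\psi(\rho)\,f^2\,d\mu\le C\,\Big(\cE(f)+\int f^2d\mu\Big).$$
\end{definition}

The faster the rate, the stronger the global inequality \cite{CGWW}. As $\rho$ has Gaussian tails,
the logarithmic Sobolev inequality requires the rate $R^2$, which is the Euclidean one. Our two
theorems say that in negative curvature the true rate is $R$.

\begin{theorem}\label{thmpos}
Assume that each de Rham factor of $N$ is Euclidean, or has negative sectional curvature, or is a
symmetric space of non-compact type. Then for all $x,y$,
\begin{enumerate}
\item $\Ent_\mu(f^2)\le C\int\Lambda\,|Df|^2\,d\mu$ for all $f\in\cC$;
\item $\mu$ satisfies a Lyapunov inequality with rate $\psi(R)=R$;
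\item $\Var_\mu(f)\le C\,\cE(f)$ for all $f\in\cC$;
\item $\mu$ satisfies a $\Phi$-Sobolev inequality with $\Phi(u)=\sqrt{\log(e+u)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmneg}
Assume only that $N$ is not isometric to the product of a Euclidean space and a compact manifold
(either of which may be a point). Then for all $x,y$ and all large $\lambda$ there exists
$f_\lambda\in\cC$ such that
\begin{equation}\label{eqtest}
\begin{gathered}
\int f_\lambda^2\,d\mu=1,\qquad \cE(f_\lambda)\le C\lambda,\\
\rho\ge c\lambda\ \text{ on }\{f_\lambda\ne0\},\qquad \mu(f_\lambda\ne0)\le e^{-c\lambda^2}.
\end{gathered}
\end{equation}
Consequently a Lyapunov inequality can hold only if $\psi(R)=O(R)$, and a $\Phi$-Sobolev inequality
only if $\Phi(u)=O(\sqrt{\log u})$, at infinity. In particular the logarithmic Sobolev inequality
fails, even in its defective form.
\end{theorem}

Both theorems apply to the hyperbolic space of any dimension $n\ge2$. Now let $M$ be a compact
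manifold. If $M$ is not simply connected, its loop space is disconnected, and the meaningful
question concerns each component separately.

\begin{corollary}\label{corcompact}
Let $M$ be a compact connected Riemannian manifold of dimension at least $2$. Consider one homotopy
class of paths between two given points of $M$, with the conditioned bridge measure and the
Ornstein-Uhlenbeck form.
\begin{enumerate}
\item If $M$ has negative sectional curvature, there is a spectral gap, and a $\Phi$-Sobolev
inequality holds if and only if $\Phi(u)=O(\sqrt{\log u})$.
\item If the logarithmic Sobolev inequality holds, then the universal cover of $M$ is the product
of a Euclidean space and a compact manifold, and $\pi_1(M)$ is virtually abelian.
\item If $M$ is aspherical (for instance non-positively curved, or a torus with an arbitrary
metric), the logarithmic Sobolev inequality holds if and only if $M$ is flat.
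\end{enumerate}
\end{corollary}

In Section \ref{seclyap} we prove the four inequalities of Theorem \ref{thmpos} under an assumption
on the volume density. This assumption is checked in Section \ref{secex}. Section \ref{sechol},
which can be read independently, contains the proof of Theorem \ref{thmneg}. The last section
returns to compact manifolds.

\section{\bf From a weighted inequality to Lyapunov, then to Poincar\'e.}\label{seclyap}

Put $r=d(\cdot,y)$. In non-positive curvature $\exp_y$ is a diffeomorphism. We denote by $\theta$
its Jacobian, viewed as a function on $N$, so that $\Delta r=(n-1)/r+\partial_r\log\theta$. In this
section we work under the following hypothesis.

\begin{assumption}\label{ass}
The sectional curvature of $N$ is non-positive, and $\nabla\log\theta$ and $\nabla^2\log\theta$ are
bounded.
\end{assumption}

\subsection{\bf Replacing the heat kernel.}

Define
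$$k_t=(2\pi t)^{-n/2}\,e^{-r^2/2t}\,\theta^{-1/2},\qquad
V=\tfrac18|\nabla\log\theta|^2-\tfrac14\Delta\log\theta .$$
Then $V$ is bounded and $(\frac12\Delta-\partial_t)k_t=Vk_t$. The semi-classical bridge of Elworthy
and Truman \cite{ET} (see also \cite{Li}) is the diffusion started at $x$ with generator
$\frac12\Delta+\nabla\log k_{1-s}\cdot\nabla$. Call $\tilde\mu$ its law. The drift of $r(X_s)$ is
$\frac{n-1}{2r}-\frac r{1-s}$, so $r(X_s)$ is distributed as the norm of a Euclidean Brownian bridge
ending at $0$. In particular the process does not explode, it ends at $y$, and $\rho$ has Gaussian
tails under $\tilde\mu$.

The formula of \cite{ET} expresses $p_t(\cdot,y)/k_t$ as the mean of $\exp\int_0^tV(X_s)ds$ along
the semi-classical bridge of lifetime $t$. Hence $|\log(p_t(\cdot,y)/k_t)|\le t\|V\|_\infty$. By
Girsanov's theorem, the density of $\mu$ with respect to $\tilde\mu$ on $\sigma(X_s,s\le t)$, $t<1$,
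is
$$\frac{p_{1-t}(X_t,y)}{k_{1-t}(X_t)}\ \frac{k_1(x)}{p_1(x,y)}\ \exp\int_0^tV(X_s)\,ds .$$
It is bounded above and below uniformly in $t$. Therefore, for some $\varepsilon>0$,
\begin{equation}\label{eqequiv}
c\le\frac{d\mu}{d\tilde\mu}\le C,\qquad\int e^{\varepsilon\Lambda^2}d\mu<+\infty .
\end{equation}

We transport tensors at $X_s$ back to $T_xN$ by $\pt_s$, and set
$$B_s=\tfrac12\Ric-\nabla^2\log k_{1-s}=\frac{A_s}{1-s}+S_s,$$
where $A_s=\frac12\nabla^2r^2$ and $S_s=\frac12(\Ric+\nabla^2\log\theta)$. The operators $S_s$ are
uniformly bounded. Since the curvature is bounded and non-positive, the Hessian comparison theorem
gives
\begin{equation}\label{eqcomp}
I\le A_s\le C\Lambda\,I .
\end{equation}
Let $Q_{s,t}$ solve $\partial_tQ_{s,t}=-B_tQ_{s,t}$ with $Q_{s,s}=I$. We use the logarithmic Sobolev
inequality for the damped gradient, which holds for a non-explosive diffusion with smooth drift as
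soon as the tensor $B$ is bounded below (\cite{CHL}; see \cite{Ch}, Section 4, for time dependent
generators). Applied on $[0,s_l]$, it states that for a smooth compactly supported cylinder function
$f$,
\begin{equation}\label{eqdamped}
\Ent_{\tilde\mu}(f^2)\le2\int\!\!\int_0^1|\eta_s|^2\,ds\,d\tilde\mu,\qquad
\eta_s=\sum_{i:\,s_i>s}Q_{s,s_i}^*\,\pt_{s_i}^{-1}\nabla_if .
\end{equation}

\subsection{\bf A linear weight.}

Comparing a damped gradient with $Df$, path by path, is the method of Aida \cite{A00,A15}. The next
lemma gains one power of the weight by using the positivity of $A_s$ and not only its norm.

\begin{lemma}\label{lemode}
Let $A_s$, $S_s$ be symmetric operators, continuous in $s\in[0,1[$, with $I\le A_s\le KI$ and
$|S_s|\le\sigma$. For $v\in\LL^2[0,1]$ let $h$ solve
$$h'+\frac{A_sh}{1-s}+S_sh=v,\qquad h_0=0 .$$
Then $h\in H^1_0$ and $\|h'\|_2^2\le C_\sigma K\,\|v\|_2^2$, where $C_\sigma$ depends only on
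$\sigma$.
\end{lemma}

\begin{proof}
Almost everywhere $|h|'\le(\sigma-\frac1{1-s})|h|+|v|$, hence
$$\frac{|h_s|}{1-s}\le e^\sigma\int_0^s\frac{|v_u|}{1-u}\,du .$$
The Cauchy-Schwarz inequality shows that $h_s\to0$ as $s\to1$. By Hardy's inequality,
$w_s=h_s/(1-s)$ satisfies $\|w\|_2\le2e^\sigma\|v\|_2$. Next,
$$\frac d{ds}\,\frac{|h|^2}{2(1-s)}=\frac12|w|^2-\langle Aw,w\rangle+\langle v-Sh,w\rangle .$$
The function differentiated on the left is non-negative and vanishes at $0$. Integrating, we get
$$\int_0^1\langle Aw,w\rangle\,ds\le\frac12\|w\|_2^2+\|v-Sh\|_2\|w\|_2\le C_\sigma\|v\|_2^2 .$$
It remains to use $|Aw|^2\le K\langle Aw,w\rangle$ and $h'=v-Sh-Aw$.
\end{proof}

\begin{proposition}\label{propweight}
Under Assumption \ref{ass}, $\Ent_\mu(f^2)\le C\int\Lambda|Df|^2d\mu$ for all $f\in\cC$.
\end{proposition}

\begin{proof}
Let $f$ be smooth and compactly supported, and fix a path. For $v\in\LL^2[0,1]$, the function
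$h_t=\int_0^tQ_{s,t}v_s\,ds$ is the one of Lemma \ref{lemode}, with $K=C\Lambda$ by \eqref{eqcomp}.
Thus
$$\int_0^1\langle\eta_s,v_s\rangle\,ds=D_hf\le C\sqrt\Lambda\,|Df|\,\|v\|_2 ,$$
that is $\|\eta\|_2^2\le C\Lambda|Df|^2$. With \eqref{eqdamped} this proves the inequality for
$\tilde\mu$. It passes to $\mu$ by \eqref{eqequiv} and the Holley-Stroock bound
$\Ent_\mu\le\|d\mu/d\tilde\mu\|_\infty\Ent_{\tilde\mu}$. Since $\Lambda$ is integrable and the
finite dimensional marginals have densities, it extends to $\cC$ by truncation and regularization.
\end{proof}

\subsection{\bf Removing the weight.}

Relations between weighted logarithmic Sobolev inequalities and Lyapunov conditions were studied in
finite dimension in \cite{CGW}. The following argument is in the same spirit.

\begin{theorem}\label{thmlyap}
Under Assumption \ref{ass}, statements (2), (3) and (4) of Theorem \ref{thmpos} hold.
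\end{theorem}

\begin{proof}
Let $\Lambda_j=1+\max_{0<i<2^j}r(X_{i2^{-j}})$. Then $\Lambda_j\uparrow\Lambda$, and
$|D\Lambda_j|\le1$ because $\|h\|_\infty\le\|h'\|_2$. For $f\in\cC$ apply Proposition
\ref{propweight} to $f\Lambda_j^{-1/2}\in\cC$ and let $j\to\infty$. By dominated convergence,
$g=f\Lambda^{-1/2}$ satisfies
\begin{equation}\label{eqentg}
\Ent_\mu(g^2)\le C\Big(\cE(f)+\int f^2d\mu\Big).
\end{equation}
The variational formula for the entropy gives
$$\varepsilon\int\Lambda^2g^2d\mu\le\Ent_\mu(g^2)+\int g^2d\mu\ \log\int e^{\varepsilon\Lambda^2}d\mu .$$
In view of \eqref{eqequiv} and \eqref{eqentg} we obtain (2), namely
\begin{equation}\label{eqlyap}
\int\Lambda f^2d\mu\le C\Big(\cE(f)+\int f^2d\mu\Big).
\end{equation}

For (3) we follow the scheme of \cite{BCG}, with $\{\Lambda\le R\}$ as the large set. Linearizing
Proposition \ref{propweight} around the constants gives $\Var_\mu(u)\le C\int\Lambda|Du|^2d\mu$ for
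$u\in\cC$. Let $\chi(s)=\min(1,(2-s)_+)$, take $R$ large, and subtract a constant from $f$ so that
$\int f\chi(\Lambda/R)d\mu=0$. Choosing $u=f\chi(\Lambda_j/R)$ and letting $j\to\infty$, we get the
local inequality
$$\int_{\Lambda\le R}f^2d\mu\le C\int_{\Lambda\le2R}\Lambda\Big(|Df|^2+\frac{f^2}{R^2}\Big)d\mu
\le CR\,\cE(f)+\frac CR\int f^2d\mu .$$
On the complement, \eqref{eqlyap} yields
$$\int_{\Lambda>R}f^2d\mu\le\frac CR\Big(\cE(f)+\int f^2d\mu\Big).$$
The constants do not depend on $R$. Adding the two bounds and fixing $R$ large enough gives
$\Var_\mu(f)\le\int f^2d\mu\le C\,\cE(f)$.

For (4), let $\int f^2d\mu=1$ and again $g=f\Lambda^{-1/2}$. We have
$\sqrt a\le\Lambda+a/\Lambda$ for $a\ge0$, and $e+f^2\le\Lambda(e+g^2)$. Hence
$$f^2\sqrt{\log(e+f^2)}\le\Lambda f^2+g^2\log\Lambda+g^2\log(e+g^2)
\le\Lambda f^2+f^2+g^2\log g^2+e .$$
As $\int g^2d\mu\le1$, the integral of $g^2\log g^2$ is at most $\Ent_\mu(g^2)$. We conclude by
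\eqref{eqentg} and \eqref{eqlyap}.
\end{proof}

\begin{remark}
There is an actual Lyapunov function behind \eqref{eqlyap}, which can be obtained from the
Lax-Milgram theorem as in \cite{CGZ}. For suitable $b,\delta>0$ the form
$q(f,g)=\cE(f,g)+\int(b-\delta\Lambda)fg\,d\mu$ is continuous and coercive on the domain of $\cE$.
Let $W$ solve $q(W,g)=b\int g\,d\mu$ for all $g$. Then $q(W-1,g)=\delta\int\Lambda g\,d\mu$, and the
choice $g=(W-1)_-$ shows that $W\ge1$. In the weak sense, $LW=(b-\delta\Lambda)W-b$.
\end{remark}

\section{\bf Examples.}\label{secex}

An isometry of $N$ permutes the de Rham factors. A subgroup of finite index thus preserves each
factor, so that each factor has a cocompact isometry group. Moreover $\theta$ is multiplicative on
products, and $\theta=1$ on $\R^k$. To finish the proof of Theorem \ref{thmpos} it is therefore
enough to check Assumption \ref{ass} in the two cases below.

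\subsection{\bf Variable negative curvature.}

The next statement is a form of the classical uniform smoothness of large spheres in negative
curvature. We include a proof.

\begin{proposition}
If $N$ has negative sectional curvature, then Assumption \ref{ass} holds.
\end{proposition}

\begin{proof}
As $\log\theta$ is smooth, we may work on $\{r\ge1\}$. Put $\xi=\nabla r$ and $U=\nabla^2r$. By
cocompactness the curvature lies between two negative constants. So $U$ is bounded, $U\xi=0$, and
$U\ge\kappa>0$ on $\xi^\perp$. For a covariant $k$-tensor field $T$ define
$$(\mathcal DT)(e_1,\dots,e_k)=(\nabla_\xi T)(e_1,\dots,e_k)+\sum_{i=1}^kT(e_1,\dots,Ue_i,\dots,e_k).$$
Diagonalizing $U$, we see that
$$\tfrac12\,\partial_r|T|^2\le-\kappa|T|^2+\kappa\,T(\xi,\dots,\xi)^2+|T|\,|\mathcal DT| .$$
Integrate this along the rays issued from the compact sphere $\{r=1\}$. It follows that
\begin{equation}\label{eqprinciple}
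\text{if $\mathcal DT$ and $T(\xi,\dots,\xi)$ are bounded, then $T$ is bounded.}
\end{equation}
Note also that $\nabla^kw(\xi,\dots,\xi)=\partial_r^kw$ for any function $w$, because
$\nabla_\xi\xi=0$.

Let $k\ge3$ and differentiate $k$ times the identity $\langle\nabla r,\nabla r\rangle=1$. Consider
the terms of the Leibniz formula in which one of the two factors receives at most one derivative.
After reordering the derivatives they add up to $2\mathcal D\nabla^kr$. The remaining terms, and
those created by the reordering, only involve the curvature, its derivatives, and the $\nabla^jr$
with $1\le j\le k-1$. Since $\partial_r^kr=0$, \eqref{eqprinciple} shows by induction that all the
$\nabla^kr$, $k\ge1$, are bounded.

Now let $w=\log\theta$. The function $\partial_rw=\langle\xi,\nabla w\rangle=\Delta r-(n-1)/r$ is
bounded with all its derivatives. As $\mathcal D\nabla w=\nabla(\partial_rw)$, \eqref{eqprinciple}
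shows that $\nabla w$ is bounded. Next, $\mathcal D\nabla^2w-\nabla^2(\partial_rw)$ is a sum of
contractions of $\nabla w$ with $\nabla^3r$, or with $\xi$ and the curvature. So it is bounded, and
\eqref{eqprinciple} applies to $\nabla^2w$.
\end{proof}

\subsection{\bf Symmetric spaces of non-compact type.}

Let $\mathfrak a\subset T_yN$ be tangent to a maximal flat, with positive roots $\alpha$ of
multiplicities $m_\alpha$ (see \cite{He}). The function $\log\theta$ is invariant under the isotropy
group of $y$. Its value at $\exp_yH$, $H\in\mathfrak a$, is
$$F(H)=\sum_{\alpha}m_\alpha\log\frac{\sinh\alpha(H)}{\alpha(H)} .$$
The first and second derivatives of $F$ are bounded on $\mathfrak a$. At a regular point we have
$|\nabla\log\theta|=|\nabla F|$, and the eigenvalues of $\nabla^2\log\theta$ are those of
$\nabla^2F$ together with the numbers $\alpha(\nabla F(H))\coth\alpha(H)$. By invariance under the
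Weyl group, $\alpha(\nabla F)$ vanishes on $\ker\alpha$. Hence
$|\alpha(\nabla F(H))|\le C\min(1,|\alpha(H)|)$, and all the eigenvalues are bounded. Regular points
being dense, Assumption \ref{ass} holds. The proof of Theorem \ref{thmpos} is complete.

\section{\bf Holonomy, and the optimality of the linear rate.}\label{sechol}

We first describe the idea. Let $\varphi$ be a Lipschitz function on $N$ with linear growth. The
weight $\exp(\lambda\varphi(X_s)+\lambda\varphi(X_{s'}))$, with $s<s'$ close to $1/2$, pulls the
path to a distance of order $\lambda$. In $\R^n$ the two gradients add up, and the energy is of
order $\lambda^2$. Suppose now that between $s$ and $s'$ the path runs around a loop whose holonomy
reverses $\nabla\varphi$. The pull is unchanged. But $D$ compares the two gradients by parallel
transport, so they now cancel, and they only contribute $\lambda^2(s'-s)$ to the energy. Forcing the
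path around the loop will cost $1/(s'-s)$. The choice $s'-s\approx1/\lambda$ gives a total of order
$\lambda$.

No sign of the curvature is assumed in this section. We write $u\asymp v$ when $cv\le u\le Cv$.

\subsection{\bf Short bridges.}

For $0<t\le1$ and $d=d(z,z')$ we have
\begin{equation}\label{eqgauss}
c\,t^{-n/2}e^{-Cd^2/t}\le p_t(z,z')\le C\,t^{-n/2}e^{-cd^2/t},
\end{equation}
\begin{equation}\label{eqgrad}
|\nabla_z\log p_t(z,z')|\le C\Big(\frac dt+\frac1{\sqrt t}\Big).
\end{equation}
The first line consists of the Li-Yau bounds \cite{LY}. The second follows from the first and from
Hamilton's estimate $s|\nabla\log u_s|^2\le C\log(\sup u/u_s)$, $s\le1$, applied to
$u_s=p_{t/2+s}(\cdot,z')$. That estimate is valid for bounded positive solutions of the heat
equation on a complete manifold with Ricci curvature bounded below \cite{Ko}.

When $z$ and $z'$ are close, $P_{z,z'}$ denotes the parallel transport along the minimizing geodesic
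from $z$ to $z'$.

\begin{lemma}\label{lemshort}
There exists $r_0>0$, smaller than the injectivity radius, such that for $d(z,z')\le r_0$ and $\tau$
small,
$$p_\tau(z,z')\asymp\tau^{-n/2}e^{-d(z,z')^2/2\tau},\qquad
\E^\tau_{z,z'}\big|\pt_{0,\tau}-P_{z,z'}\big|^2\le C\tau .$$
Here $\E^\tau_{z,z'}$ refers to the Brownian bridge of lifetime $\tau$ from $z$ to $z'$.
\end{lemma}

\begin{proof}
The heat kernel of half the connection Laplacian on $TN$ is
$K_\tau(z,z')=p_\tau(z,z')\,\E^\tau_{z,z'}[\pt_{0,\tau}^{-1}]$. On a closed manifold the short time
expansion (see \cite{Lu}, Theorem 1.1) gives, uniformly on compact sets of pairs outside the cut
locus,
\begin{align*}
p_\tau(z,z')&=(2\pi\tau)^{-n/2}e^{-d(z,z')^2/2\tau}\big(J^{-1/2}+O(\tau)\big),\\
K_\tau(z,z')&=(2\pi\tau)^{-n/2}e^{-d(z,z')^2/2\tau}\big(J^{-1/2}P_{z,z'}^{-1}+O(\tau)\big),
\end{align*}
where $J=J(z,z')>0$ is the Jacobian of the exponential map.

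These expansions also hold on $N$ for $d(z,z')\le r_0$. Indeed, by cocompactness we may keep $z$ in
a fixed compact set, and embed a large neighborhood of this set isometrically in a closed manifold.
On both manifolds, the paths which leave $B(z,1)$ contribute at most $Ce^{-c/\tau}$ to either kernel
when $d(z,z')\le1/2$, by the strong Markov property and the Gaussian upper bound. This is absorbed
in the remainders if $r_0^2<c$.

The first assertion follows, and so does $\E^\tau_{z,z'}[\pt_{0,\tau}^{-1}]=P_{z,z'}^{-1}+O(\tau)$.
Both transports are isometries, so in Hilbert-Schmidt norm
$|\pt_{0,\tau}-P_{z,z'}|^2=2n-2\tr(P_{z,z'}\pt_{0,\tau}^{-1})$. Taking the expectation ends the
proof.
\end{proof}

\subsection{\bf Reversing a gradient.}

By an \emph{$m$-gon at $z$} we mean a sequence $z_0=z,z_1,\dots,z_m=z$ with
$d(z_{j-1},z_j)\le r_0/2$, repetitions being allowed. Its holonomy is
$P_{z_{m-1},z_m}\cdots P_{z_0,z_1}$.

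\begin{lemma}\label{lemflip}
Assume that $N$ is non-compact, non-flat and de Rham irreducible. There exist an integer $m$ and a
smooth function $\varphi$ on $N$ such that
\begin{enumerate}
\item $\nabla\varphi$ and $\nabla^2\varphi$ are bounded, $\varphi(y)=0$, and
$\sup_{B(y,R)}\varphi\ge R-C$ for all $R>0$;
\item at each $z\in N$ there is an $m$-gon whose holonomy sends $\nabla\varphi(z)$ to
$-\nabla\varphi(z)$.
\end{enumerate}
\end{lemma}

\begin{example}
In the hyperbolic space of curvature $-1$ this is elementary. Take $\varphi=\sqrt{1+r^2}-1$. In a
totally geodesic plane through $z$ tangent to $\nabla\varphi(z)$, draw a regular right-angled
hexagon with a vertex at $z$, and subdivide its sides. Its area is $\pi$, so its holonomy is the
rotation of this plane by $\pi$.
\end{example}

\begin{proof}[Proof of Lemma \ref{lemflip}]
We first show that, for some $m$, every element of every holonomy group $\Hol_z$ is the holonomy of
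an $m$-gon at $z$. Let $\Sigma_m$ be the compact set of holonomies of $m$-gons at $y$. These sets
increase with $m$, they are stable by inversion, and $\Sigma_m\Sigma_{m'}\subset\Sigma_{m+m'}$. So
their union $\Sigma$ is a subgroup of $\Hol_y$. It is dense in $\Hol_y$, as one sees by inscribing
polygons in a piecewise smooth loop. It is arcwise connected: $N$ is simply connected, and a
homotopy from a polygon to the constant loop can be discretized into a continuous family of polygons
with a fixed large number of vertices.

By Yamabe's theorem \cite{Ya}, $\Sigma$ is a connected Lie subgroup of $SO(T_yN)$. Being dense in
$\Hol_y$, it acts irreducibly. An irreducible connected Lie subgroup of $SO(n)$ is closed
(\cite{KN}, Appendix 5). Hence $\Sigma=\Hol_y$, and this group is compact. By Baire's theorem some
$\Sigma_m$ has non-empty interior in $\Sigma$. Finitely many of its translates cover $\Sigma$, so
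$\Sigma=\Sigma_m$ for a larger $m$. Finally, every $z$ lies within a bounded distance of the image
of $y$ by some isometry. Going there and back along a subdivided geodesic adds a bounded number of
vertices, which proves the claim.

It remains to find $\varphi$ satisfying (1) and $-\nabla\varphi(z)\in\Hol_z\nabla\varphi(z)$ for all
$z$. By the Berger-Simons theorem \cite{Si}, either the holonomy group is transitive on the unit
sphere, or $N$ is a symmetric space.

In the first case any $\varphi$ satisfying (1) will do. To get one, take a uniformly locally finite
partition of unity $(\zeta_i)$, with uniformly bounded first and second derivatives, subordinate to
balls $B(w_i,r_0)$. Then subtract from $\sum_id(y,w_i)\zeta_i$ its value at $y$.

In the second case $N$ is of non-compact type, and $\Hol_y$ is the connected isotropy group of $y$.
Let $H\in\mathfrak a$ be a unit vector orthogonal to the kernel of some root. The reflection in this
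kernel belongs to the Weyl group, so an element of $\Hol_y$ sends $H$ to $-H$. Let $\varphi$ be the
Busemann function of the ray $\exp_y(tH)$, normalized by $\varphi(\exp_y(tH))=t$. The isometries
fixing the endpoint of this ray act transitively on $N$, and they change $\varphi$ by additive
constants. Hence $\varphi$ is smooth, $|\nabla\varphi|$ and $|\nabla^2\varphi|$ are constant, and
the property just obtained for $\nabla\varphi(y)=H$ holds at every point.
\end{proof}

\subsection{\bf The test functions.}

\begin{proof}[Proof of Theorem \ref{thmneg}]
By hypothesis some irreducible de Rham factor of $N$ is non-flat and non-compact. Its isometry group
is cocompact, as noted at the beginning of Section \ref{secex}. The bridge measure and the parallel
transport of a product are the products of those of the factors. A family satisfying \eqref{eqtest}
on one factor therefore satisfies it on $N$. So we may assume that Lemma \ref{lemflip} applies to
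$N$.

Let $\lambda$ be large; no constant below depends on it. Set
$$\tau=\frac1\lambda,\qquad t=\frac{1-(m+1)\tau}2\in\Big[\frac13,\frac12\Big],\qquad
s_j=\tau+t+j\tau\quad(0\le j\le m).$$
Thus $s_0-\tau=1-s_m=t$.
\smallskip

\emph{Step 1. Choice of the polygon.}
Let $a(z)=p_t(y,z)e^{\lambda\varphi(z)}$. By \eqref{eqgauss},
\begin{equation}\label{eqa}
-C-Cr(z)^2+\lambda\varphi(z)\le\log a(z)\le C-c\,r(z)^2+C\lambda\,r(z),
\end{equation}
where $r=d(\cdot,y)$. So the continuous function $z\mapsto\int_{B(z,\sqrt\tau)}a$ tends to $0$ at
infinity, and attains its maximum at some point $z_*$. A ball of radius $2\sqrt\tau$ is covered by a
bounded number of balls of radius $\sqrt\tau$, hence
\begin{equation}\label{eqdouble}
\int_{B(z_*,2\sqrt\tau)}a\le C\int_{B(z_*,\sqrt\tau)}a .
\end{equation}
Fix a small $\delta>0$ and take $z$ with $r(z)\le\delta\lambda$ and $\varphi(z)\ge\delta\lambda-C$.
The lower bound in \eqref{eqa} gives $\log a\ge c\lambda^2$ on $B(z,\sqrt\tau)$. By maximality, and
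since balls of radius $\sqrt\tau$ have comparable volumes, $\log a\ge c\lambda^2$ at some point of
$B(z_*,\sqrt\tau)$. The upper bound in \eqref{eqa} then forces
\begin{equation}\label{eqfar}
c\lambda\le r(z_*)\le C\lambda .
\end{equation}
Let $z_0=z_*,z_1,\dots,z_m=z_*$ be an $m$-gon whose holonomy reverses $\nabla\varphi(z_*)$.
\smallskip

\emph{Step 2. Definition of the function.}
Our function depends on
$$(w,x_0,\dots,x_m)=(X_\tau,X_{s_0},\dots,X_{s_m}).$$
For $i=1,2$ let $\Omega_i$ be the event
$$d(w,y)\le i\tau,\qquad d(x_j,z_j)\le i\sqrt\tau\quad(0\le j\le m).$$
With $\chi(s)=\min(1,(2-s)_+)$ as before, define
\begin{align*}
\zeta&=\chi\Big(\frac{d(w,y)}\tau\Big)\prod_{j=0}^m\chi\Big(\frac{d(x_j,z_j)}{\sqrt\tau}\Big),\\
G&=\frac\lambda2\big(\varphi(x_0)+\varphi(x_m)\big)+\frac\lambda4\sum_{j=1}^md(x_{j-1},x_j)^2,
\end{align*}
and $f=\zeta e^G$. Then $f\in\cC$, $\zeta=1$ on $\Omega_1$, and $\zeta=0$ outside $\Omega_2$. On
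$\Omega_2$ we have $d(x_{j-1},x_j)\le r_0$. The variable $w$ only serves to make the two long pieces
of the path alike when $x\ne y$.

Under $\mu$ the density of $(w,x_0,\dots,x_m)$ is
$$\frac1{p_1(x,y)}\ p_\tau(x,w)\,p_t(w,x_0)\prod_{j=1}^mp_\tau(x_{j-1},x_j)\ p_t(x_m,y).$$
On $\Omega_2$, by \eqref{eqgrad} and \eqref{eqfar}, the gradients in $w$ of $\log p_\tau(x,w)$ and
$\log p_t(w,x_0)$ are at most $C\lambda$. As $d(w,y)\le2/\lambda$, replacing $w$ by $y$ changes
these two kernels by bounded factors. By Lemma \ref{lemshort}, the product of the density and
$e^{2G}$ is thus, on $\Omega_2$,
$$\asymp\ p_\tau(x,y)\,\tau^{-nm/2}\,a(x_0)\,a(x_m).$$
Now use \eqref{eqdouble} in the variables $x_0$ and $x_m$, and volume doubling for small balls in
the other variables. We obtain
\begin{equation}\label{eqnorm}
\int_{\Omega_2}e^{2G}d\mu\le C\int_{\Omega_1}e^{2G}d\mu\le C\int f^2d\mu .
\end{equation}

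\emph{Step 3. The energy.}
For a function of one position, $|Dg(X_s)|^2\le s|\nabla g|^2$. The first factor of $\zeta$ is
$\lambda$-Lipschitz and is evaluated at time $\tau$. The other factors are $\sqrt\lambda$-Lipschitz.
Hence
\begin{equation}\label{eqzeta}
|D\zeta|^2\le C\lambda .
\end{equation}
For a function $g(X_s,X_{s'})$ of two positions, with $s<s'$, we write
$$D_hg=\langle\pt_{s,s'}\nabla_1g+\nabla_2g,\pt_{s'}h_s\rangle
+\langle\nabla_2g,\pt_{s'}(h_{s'}-h_s)\rangle,$$
which gives
\begin{equation}\label{eqtwo}
|Dg|\le|\pt_{s,s'}\nabla_1g+\nabla_2g|+\sqrt{s'-s}\ |\nabla_2g| .
\end{equation}
We work on $\Omega_2$ and put $P_j=P_{x_{j-1},x_j}$ and $e_j=|\pt_{s_{j-1},s_j}-P_j|$.

For $g=d(x_{j-1},x_j)^2$, the first variation formula gives $P_j\nabla_1g+\nabla_2g=0$. So
\eqref{eqtwo} yields $|Dg|\le C(e_j+\sqrt\tau)$.

For $g=\varphi(x_0)+\varphi(x_m)$, we have $|\pt_{s_0,s_m}-P_m\cdots P_1|\le\sum_je_j$, all these
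maps being isometries. So \eqref{eqtwo} yields
$$|Dg|\le|P_m\cdots P_1\nabla\varphi(x_0)+\nabla\varphi(x_m)|+C\sum_je_j+C\sqrt\tau .$$
The first term on the right is a function of $(x_0,\dots,x_m)$. It is Lipschitz with a constant
independent of $\lambda$, by cocompactness and the bounds on $\nabla\varphi$ and $\nabla^2\varphi$.
It vanishes at $(z_0,\dots,z_m)$ by the choice of the polygon. Hence it is at most $C\sqrt\tau$.

Altogether $|DG|\le C\lambda(\sqrt\tau+\sum_je_j)$ on $\Omega_2$. Given $(w,x_0,\dots,x_m)$, the
path on $[s_{j-1},s_j]$ is a Brownian bridge of lifetime $\tau$. Lemma \ref{lemshort} then shows
that, on $\Omega_2$,
\begin{equation}\label{eqG}
\E_\mu\big[\,|DG|^2\ \big|\ w,x_0,\dots,x_m\big]\le C\lambda^2\tau=C\lambda .
\end{equation}
Combining \eqref{eqzeta}, \eqref{eqG} and \eqref{eqnorm}, we find
$$\cE(f)\le2\int_{\Omega_2}\big(|D\zeta|^2+|DG|^2\big)e^{2G}d\mu
\le C\lambda\int_{\Omega_2}e^{2G}d\mu\le C\lambda\int f^2d\mu .$$

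\emph{Step 4. Conclusion.}
Let $f_\lambda=f/\|f\|_{\LL^2(\mu)}$. By \eqref{eqfar}, $\rho\ge c\lambda$ on $\Omega_2$. By
\eqref{eqfar} and \eqref{eqgauss},
$$\mu(\Omega_2)\le\int_{B(z_*,2\sqrt\tau)}\frac{p_{1-t}(x,z)\,p_t(z,y)}{p_1(x,y)}\,dz
\le e^{-c\lambda^2}.$$
This proves \eqref{eqtest}.

A Lyapunov inequality applied to $f_\lambda$ gives $\psi(c\lambda)\le C\lambda$. Next, by the last
bound in \eqref{eqtest}, the set $\{f_\lambda^2<\frac12e^{c\lambda^2}\}$ carries at most one half of
$\int f_\lambda^2d\mu$. So a $\Phi$-Sobolev inequality gives
$\Phi(\frac12e^{c\lambda^2})\le C\lambda$. Since these bounds hold for all large $\lambda$, we get
$\psi(R)=O(R)$ and $\Phi(u)=O(\sqrt{\log u})$.
\end{proof}

\begin{remark}
If $N$ is as in Theorem \ref{thmpos} and is not flat, the weight in statement (1) is also optimal
among powers of $\Lambda$. Indeed, with a weight $\Lambda^\beta$, $0\le\beta<1$, the proof of
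\eqref{eqlyap} applied to $g=f\Lambda^{-\beta/2}$ would give the rate $R^{2-\beta}$, which Theorem
\ref{thmneg} excludes.
\end{remark}

\section{\bf Back to compact manifolds.}\label{seccompact}

\begin{proof}[Proof of Corollary \ref{corcompact}]
Let $N$ be the universal cover of $M$. Lifting identifies the given homotopy class with the set of
paths from some $x$ to some $y$ in $N$. It sends the conditioned bridge measure to $\mu$, and it
commutes with parallel transport. We check that the two Dirichlet forms coincide.

Cylinder functions on $M$ lift to elements of $\cC$. Conversely let $f\in\cC$, and take partitions
of $[0,1]$ which contain the times of $f$ and whose mesh tends to $0$. Let $\ell$ be the largest
distance in $M$ between the positions at two consecutive times of the partition, and let $\iota$ be
the injectivity radius of $M$. Evaluate $f$ on the lift of the inscribed geodesic polygon, and
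multiply the result by $\chi(4\ell/\iota)$. This defines Lipschitz cylinder functions on $M$ which
are uniformly bounded, together with their gradients $D$. They agree with $f$, as do the gradients,
when the path oscillates by less than $\iota/4$ on each interval of the partition. The probability
of this event tends to $1$, so they converge to $f$ in the norm of the form.

Statement (1) and the splitting in (2) now follow from Theorems \ref{thmpos} and \ref{thmneg}. If
$N=\R^k\times N_0$ with $N_0$ compact, then $\pi_1(M)$ maps with finite kernel onto a
crystallographic group of $\R^k$. So it is virtually abelian, exactly as in \cite{CG}. If in
addition $N$ is contractible, then $N_0$ is a point and $M$ is flat. Conversely, if $M$ is flat then
$\mu$ is Gaussian with Cameron-Martin space $H^1_0$, and \cite{G75} applies.
\end{proof}

\begin{remark}
The splitting in Corollary \ref{corcompact} (2) is the one which Cheeger and Gromoll \cite{CG}
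deduce from $\Ric\ge0$. It is only a necessary condition, as Eberle's examples \cite{Eb} show, and
we make no claim about the compact factor. Nor do we prove the spectral gap for every compact
manifold of non-positive curvature. For such manifolds the logarithmic Sobolev inequality is decided
by Corollary \ref{corcompact} (3), but we have checked Assumption \ref{ass} only in the cases listed
in Theorem \ref{thmpos}.
\end{remark}

\end{document}
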